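\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newcommand\Zb{\mathbb{Z}}
\newcommand\Eb{\mathbb{E}}
\newcommand\Pb{\mathbb{P}}
\newcommand\bz{\bar z}
\newcommand\Ac{\mathcal{A}}
\newcommand\Ec{\mathcal{E}}
\newcommand\Lc{\mathcal{L}}
\newcommand\Mc{\mathcal{M}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\dist{\operatorname{dist}}
\newcommand\spec{\operatorname{spec}}
\newcommand\dett{\operatorname{det}_2}
\renewcommand\Im{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Quantum Hall effect and extended states\\ on the Poincar\'e disk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a charged particle on the Poincar\'e disk in a uniform magnetic field, with random Aharonov-Bohm vortices and random impurities whose strengths have an arbitrarily small Cauchy component. It is shown that the Hall conductance, defined by flux insertion, is continuous in the energy and takes integer values outside the absolutely continuous spectrum. Consequently, whatever the field, weak disorder of this kind broadens every Landau level into a band that contains an interval of absolutely continuous spectrum with ballistic transport.
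\end{abstract}

\section{Introduction}
A sufficiently strong uniform magnetic field on the Poincar\'e disk produces finitely many Landau levels below a continuum \cite{comtet}. The associated quantum Hall effect was investigated in \cite{bgm,chmm,chm}. Lisovyy \cite{lisovyy} found the resolvent and the density of states in the presence of one Aharonov-Bohm (AB) vortex, whose flat space analogs underlie the theory of disordered magnetic systems \cite{desbois}. A basic question about such systems is what becomes of a Landau level when defects are present everywhere. On the Euclidean plane one expects all states to localize, except at a single energy in each Landau band. That localization must fail at some energy was proved in \cite{gks}.

In the present paper we show that on the disk there is a whole interval of extended states. Each cell of a hyperbolic tiling is given a random vortex, a bounded random potential, and an impurity with Cauchy distributed strength, as in Lloyd's model \cite{lloyd}. We define a Hall conductance $\sigma(E)$ at every real energy and prove, with no smallness assumption, that it is continuous. Wherever $\sigma(E)\notin\Zb$, the Hamiltonian almost surely has absolutely continuous (a.c.) spectrum. The conductance therefore cannot pass from one integer to another without crossing a metallic phase. For weak disorder this happens near each Landau level, where the unperturbed spectrum is a single eigenvalue.

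A.c. spectrum has been obtained for random operators on trees \cite{klein,aw}, for Hall systems with an edge \cite{fgw} and, recently, for Anderson models on the hyperbolic square lattice \cite{becker} and on $\Zb^d$, $d\geq3$ \cite{openai}. Physical accounts of the hyperbolic Anderson transition are given in \cite{chen,altland}. To our knowledge, no a.c. spectrum had been found in the bulk of a disordered Landau band.

Several ingredients of the proof are borrowed. The conductance is defined by inserting a flux quantum \cite{laughlin,ass}, through a regularized form of the winding invariant of two unitaries \cite{exel}. Cauchy averaging turns impurities into absorbers \cite{lloyd}. We regard these as leads \cite{buttiker} and consider the flow of their scattering matrix \cite{kitaev}. For the relation between transmission and a.c. spectrum in one dimension, see \cite{bjlp}. The new observation is that replacing an absorber by an impurity changes the mean conductance by a weighted sum of areas of triangles, and that on the disk these areas are bounded. The resulting picture is a quantum analog of the intermediate phase of hyperbolic percolation \cite{bs}, and as there we use mass transport.

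Section~2 introduces the Hamiltonian and its resolvent. In Section~3 we define the conductance and estimate its distance to the integers. Its continuity is proved in Section~4. The main results, Theorems~\ref{thm1} and~\ref{thm2}, are obtained in Section~5. The appendices contain the elliptic and geometric estimates.

\section{Disordered Hamiltonian on the Poincar\'e disk}
\subsection{Basic formulas}
Let $D$ be the disk $|z|<1$ with the metric $4\,dz\,d\bz/(1-|z|^2)^2$ of curvature $-1$, the distance $d$ and the area measure $\mu$. This is the case $R=2$ of \cite{lisovyy}. A uniform field $b\geq0$ has the potential
\[
\Ac^{(b)}=-ib\,\frac{\bz\,dz-z\,d\bz}{1-|z|^2}\,.
\]
Write $\nabla_{\!\Ac}=d+i\Ac$. The Hamiltonian $H_b=\nabla_{\!\Ac}^*\nabla_{\!\Ac}$ with $\Ac=\Ac^{(b)}$ has the continuous spectrum $[\frac14+b^2,\infty)$ and the Landau levels
\begin{equation}\label{landau}
E_n=\tfrac14+b^2-\left(b-n-\tfrac12\right)^2,\qquad 0\leq n<b-\tfrac12 .
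\end{equation}
The level $E_n$ consists of one state for each integer angular momentum $m\leq n$; see \cite{comtet} or \cite[Section 5]{lisovyy}.

Let $\Gamma$ be a discrete group of orientation-preserving isometries with a compact convex fundamental polygon $Q$, containing $0$ in its interior. Its unit element is denoted by $o$. For $j\in\Gamma$ put $Q_j=jQ$ and $z_j=j(0)$, and let $1_j$ be the indicator of $Q_j$. Fix a continuous function $u\geq0$, $u\not\equiv0$, supported in the interior of $Q$, and put $u_j=u\circ j^{-1}$. The disorder consists of three independent families of independent identically distributed variables:
\begin{itemize}
\item fluxes $\nu_j\in(-1,0]$, with an arbitrary law;
\item jointly measurable real random functions $v_j$ on $Q$, with $|v_j|\leq M$ and an otherwise arbitrary law; we set $v=v_j\circ j^{-1}$ on $Q_j$;
\item couplings $\omega_j$ with the Cauchy density $\gamma/\pi(\omega^2+\gamma^2)$, where $\gamma>0$.
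\end{itemize}
The first two families may vanish identically.

To describe the vortices, choose smooth closed real forms $\Ac_j$ on $D\setminus\{z_j\}$ with circulation $2\pi$ around $z_j$, supported within unit distance of a radial ray going outwards from $z_j$. The sum $\Ac=\Ac^{(b)}+\sum_j\nu_j\Ac_j$ is locally finite. Let $H^{(\nu)}$ be the Friedrichs extension of $\nabla_{\!\Ac}^*\nabla_{\!\Ac}$ from smooth functions with compact support away from the points $z_j$. This is the regular boundary condition of \cite{lisovyy}. Our Hamiltonian is
\begin{equation}\label{ham}
H=H^{(\nu)}+v-\sum_{j\in\Gamma}\omega_ju_j .
\end{equation}
Shifting all random variables by $g\in\Gamma$ conjugates $H$ by the isometry $g$ followed by a gauge transformation. This conjugation takes $1_j$ to $1_{gj}$.

We write $\zeta=E+i\eta$, with $0\leq\eta\leq1$ and $E$ in a fixed bounded interval. Constants $C$ depend only on this interval and on $\Gamma,Q,u,b,M$. Constants $C'$ may depend on further parameters, as indicated. The Hilbert-Schmidt (HS) norm is denoted by $\|\cdot\|_2$.

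\subsection{Self-adjointness}
Choose $\delta>0$ so small that the $3\delta$-neighbourhood $O$ of $\partial Q$ stays away from all points $z_j$ and from the supports of all $u_j$. Let $O'$ be the $\delta$-neighbourhood of $\partial Q$, and let $\vartheta\in C_0^\infty(O)$ be equal to $1$ on $O'$. Their translates are $O_k$, $O_k'$, $\vartheta_k$. After an isometry and a gauge transformation, the vector potential on $O_k$ is $\Ac^{(b)}+\nu_k\,d\arg z$. Hence, if $(H^{(\nu)}+v-\zeta)\psi=\phi$ on $O_k$, interior elliptic estimates give, in this gauge,
\begin{equation}\label{ell}
\|\nabla_{\!\Ac}\psi\|_{L^2(\operatorname{supp}\vartheta_k)}+\|\vartheta_k\psi\|_{H^2}\leq C\bigl(\|\psi\|_{L^2(O_k)}+\|\phi\|_{L^2(O_k)}\bigr).
\end{equation}
The bound on the first term follows by integration by parts, so it is unaffected if a non-negative constant is added to $v$.

Fix a smooth partition of unity $\chi_j=\chi\circ j^{-1}$ with $\chi$ supported in $Q\cup O'$. Define $H$ first on the compactly supported elements of the domain of $H^{(\nu)}$. Suppose that $H^*\psi=\pm i\psi$, and put $\chi_\Lambda=\sum_{j\in\Lambda}\chi_j$ for finite $\Lambda\subset\Gamma$. The commutator $[H,\chi_\Lambda]$ is supported in the sets $O_k'$ along the boundary of $\Lambda$. By (\ref{ell}), $\chi_\Lambda\psi$ belongs to the domain, and
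\[
\|\chi_\Lambda\psi\|\leq\|(H\mp i)\chi_\Lambda\psi\|=\|[H,\chi_\Lambda]\psi\|\to0\qquad\text{as }\Lambda\uparrow\Gamma .
\]
Thus $\psi=0$, and $H$ is essentially self-adjoint for all real $\omega_j$.

\subsection{Resolvent}
It will be useful to allow complex couplings $w_j$, with $\Im w_j$ non-negative and bounded in $j$. Set
\begin{equation}\label{GS}
\begin{gathered}
G=\Bigl(H^{(\nu)}+v-\sum\nolimits_jw_ju_j-\zeta\Bigr)^{-1},\\
a=\eta+\sum\nolimits_j(\Im w_j)\,u_j,\qquad S=1+2i\,a^{1/2}Ga^{1/2}.
\end{gathered}
\end{equation}
For $\eta>0$ we have $\|G\|\leq1/\eta$. The identity
\begin{equation}\label{ward}
\Im G=G^*aG=GaG^*
\end{equation}
shows that $S$ is unitary.

We say that configurations $(\nu,w)$ \emph{converge locally} if each $\nu_j$ is eventually constant, each $w_j$ converges, and the $\Im w_j$ stay uniformly bounded. Here $v$ and $\zeta$ are fixed and $\eta>0$. Since compactly supported functions form a core, $G$ and $G^*$ then converge strongly.

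A bounded function $f$ on $\Gamma$ is identified with the operator $\sum_jf_j1_j$. Let $|\nabla f|_k$ be the maximum of $|f_j-f_k|$ over those $j$ for which $\operatorname{supp}\chi_j$ meets $Q_k$, and let $\|\nabla f\|^2=\sum_k|\nabla f|_k^2$. Put
\[
Y_k=\|1_{O_k}(\Im G)1_{O_k}\| .
\]
By a \emph{barrier of height} $t\geq0$ we mean an additional potential equal to $t$ on $\bigcup_kO_k$ and to zero elsewhere. The following two lemmas are proved in Appendix~A.

\begin{lemma}\label{lem1}
Let $f$ be bounded and $\|\nabla f\|<\infty$.

{\rm(i)} In the presence of a barrier of any height $t\geq0$, the operators $1_kG$, $G1_k$ and $[G,f]$ are HS, and they are continuous in the HS norm under local convergence. Whenever $G$ exists,
\[
\|[G,f]\|_2\leq C(t)\,(1+\|G\|)^2\,\|\nabla f\|,
\]
where $C(t)\leq C$ and $C(t)\to0$ as $t\to\infty$.

{\rm(ii)} Let $t=0$, $\eta>0$ and $|f|\leq1$. For every finite $\Lambda\subset\Gamma$,
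\begin{equation}\label{cut}
\|[S,f]\|_2^2\leq C\sum_{k\in\Lambda}(\eta+Y_k)^{3/4}+C'\sum_{k\notin\Lambda}|\nabla f|_k^2 ,
\end{equation}
where $C'$ depends on $\eta$ and $\sup_j\Im w_j$.
\end{lemma}

\begin{lemma}\label{lem2}
If all $w_j$ lie in a compact subset $K$ of the open upper half-plane, then $G$ exists for $0\leq\eta\leq1$, and $\|G\|+\|1_kG\|_2\leq C'$ with $C'$ depending on $K$.
\end{lemma}

Write $S_{jk}=1_jS1_k$. For $j\neq k$ the number $c_{jk}=\|S_{jk}\|_2^2$ is the probability flow from $Q_k$ to $Q_j$, and
\[
\|[S,f]\|_2^2=\sum_{j\neq k}c_{jk}|f_j-f_k|^2 .
\]
This flow is conserved:
\begin{equation}\label{cons}
\sum_{k\neq j}c_{jk}=\sum_{k\neq j}c_{kj}=:c_j<\infty .
\end{equation}
Indeed, the two sums are the traces of $1_j-S_{jj}S_{jj}^*$ and $1_j-S_{jj}^*S_{jj}$. They coincide because $S_{jj}-1_j$ is HS.

\section{Hall conductance}
\subsection{Flux insertion}
Inserting one flux quantum at the origin amounts to the gauge transformation $z/|z|$. We use its discrete version $U_j=z_j/|z_j|$, $U_o=1$, which satisfies $|U_j-U_k|\leq C|z_j-z_k|$. The gradient of the function $j\mapsto z_j$ is $O(e^{-d(0,z_j)})$, so it is square summable. By Lemma~\ref{lem1},
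\begin{equation}\label{energy}
\Ec=\sum_{j\neq k}c_{jk}|z_j-z_k|^2<\infty .
\end{equation}
The unitary operator
\[
W=S^*USU^*
\]
therefore satisfies $\|W-1\|_2^2\leq C\Ec$. If $e^{i\theta_n}$ are its eigenvalues, $|\theta_n|\leq\pi$, its regularized determinant \cite[Chapter 9]{simon} is
\begin{equation}\label{det2}
\dett W=\exp\sum\nolimits_n\bigl(i\theta_n+1-e^{i\theta_n}\bigr).
\end{equation}
This determinant has modulus at least $1$, and it is Lipschitz in $W-1$ on bounded sets of HS operators.

Let $\eta>0$. We define
\begin{equation}\label{q}
q=\frac1{2\pi}\arg\dett W .
\end{equation}
To fix the branch, switch on the barrier. By Lemma~\ref{lem1}, $W\to1$ in the HS norm as $t\to\infty$. We take the branch that is continuous in $t$ and tends to $0$, and evaluate it at $t=0$.

Bounded operators with $\|A\|+\|[A,U]\|_2<\infty$ form a Banach algebra $\mathfrak B$, in which multiplication operators have their usual norm. Lemma~\ref{lem1} and the resolvent identity in $\mathfrak B$ give two facts.
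\begin{itemize}
\item[(Q1)] For $\eta$ bounded away from zero and $\Im w_j$ bounded above, $q$ is bounded uniformly over the configurations. It is continuous in $\zeta$ and under local convergence.
\item[(Q2)] If all $w_j$ lie in a compact subset of the open upper half-plane, $q$ is uniformly continuous in $\zeta$ up to $\eta=0$, uniformly over the configurations.
\end{itemize}
For (Q1), note that $W-1$ is uniformly small for $t$ beyond some $T$, and uniformly Lipschitz in $t\in[0,T]$. Hence $2\pi q$ is the sum of the small argument of $\dett W(T)$ and of the small arguments of a fixed number of ratios $\dett W(t_i)/\dett W(t_{i+1})$. Each term is continuous. For (Q2), Lemma~\ref{lem2} makes $G$ bounded, hence Lipschitz in $\zeta$, as an element of $\mathfrak B$, while $a^{1/2}$ is uniformly continuous in $\eta$.

The Hall conductance of the Hamiltonian (\ref{ham}) is defined by
\begin{equation}\label{sigma}
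\sigma(\zeta)=\Eb\,q\qquad\text{with }w_j=\omega_j .
\end{equation}
We shall see in Section~5 that in a spectral gap $q$ reduces, as $\eta\to0$, to the Hall index of \cite{ass}.

\subsection{Quantization}
In this subsection $w_j=\omega_j$, so that $c_{jk}=4\eta^2\|1_jG1_k\|_2^2$. Introduce the mean length of the flow per cell,
\[
\Lc(\zeta)=\sum_{j\neq o}d(0,z_j)\,\Eb\,c_{oj}.
\]
We are going to prove that
\begin{equation}\label{quant}
\dist\bigl(\sigma(\zeta),\Zb\bigr)\leq C\Lc(\zeta),\qquad
\Lc(\zeta)\leq C\,\Eb\,(\eta+Y_o)^{3/4}.
\end{equation}

By (\ref{det2}), $2\pi q$ equals $\sum_n(\theta_n-\sin\theta_n)$ modulo $2\pi$. Hence
\begin{equation}\label{near}
\dist(q,\Zb)\leq C\Ec .
\end{equation}
It remains to control the fluctuations of $q$. Let $g$ belong to a fixed finite generating set of $\Gamma$. The value $q^g$ of $q$ on the shifted configuration is obtained by replacing $U_j$ with $U_{gj}$. The function $g(z)/z$ has a smooth argument near the unit circle, so $U_{gj}=U_je^{ih_j}$ with $h$ real and bounded and $|h_j-h_k|\leq C|z_j-z_k|$. Let $W_s$ be formed with $Ue^{ish}$, $0\leq s\leq1$. Then
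\[
\partial_sW_s=i(S^*hS-h)W_s+i[h,W_s-1],
\]
\begin{equation}\label{dlog}
\partial_s\log\dett W_s=\Tr\bigl((W_s^{-1}-1)\,\partial_sW_s\bigr).
\end{equation}
Both factors under the trace have HS norm at most $C\Ec^{1/2}$. The branch (\ref{q}) is continuous in $s$, because the barrier makes $W_s-1$ small uniformly in $s$. Therefore
\begin{equation}\label{grad}
|q^g-q|\leq C\Ec .
\end{equation}

The group $\Gamma$ is non-amenable. Its action on mean-zero functions of independent variables is contained in a multiple of the regular representation, and so has a spectral gap (see \cite{kt}):
\[
\operatorname{Var}F\leq C\sum\nolimits_g\Eb|F^g-F|^2,
\]
the sum being over the generators. Apply this to the indicator of $\{q>x\}$ and integrate over $x$. The left side becomes half the mean distance between two independent copies of $q$, so that (\ref{grad}) gives $\Eb|q-\Eb q|\leq C\,\Eb\Ec$. Together with (\ref{near}), this yields $\dist(\sigma,\Zb)\leq C\,\Eb\Ec$. By stationarity and (\ref{B1}),
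\[
\Eb\Ec=\sum_{k\neq o}\Eb\,c_{ok}\sum_{j\in\Gamma}|j(0)-j(z_k)|^2\leq C\Lc .
\]
This proves the first inequality in (\ref{quant}).

For the second one, take an oriented geodesic $\ell$ with a marked origin. Let $x(z)$ be the arclength coordinate of the orthogonal projection of $z$ to $\ell$, and let $y(z)$ be the signed distance to $\ell$. Choose a Lipschitz function $0\leq\beta\leq1$, equal to $1$ on $[0,1]$ and vanishing outside $[-1,2]$. For $R\geq1$ put
\[
f_j=\beta\bigl(x(z_j)/R\bigr)\ \text{ if }y(z_j)>0,\qquad f_j=0\ \text{ otherwise}.
\]
Let $\Lambda$ consist of the $O(R)$ cells where $|\nabla f|_k$ involves a jump across $\ell$. Since $|\nabla x|=1/\cosh y$ and $d\mu=\cosh y\,dx\,dy$, we have $\sum_{k\notin\Lambda}|\nabla f|_k^2\leq C/R$. Thus (\ref{cut}) gives
\begin{equation}\label{cross}
\sum_{\substack{y(z_j)>0>y(z_k)\\ 0\leq x(z_j)\leq R}}\Eb\,c_{jk}\leq CR\,\Eb\,(\eta+Y_o)^{3/4}+C'/R .
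\end{equation}
Marked oriented geodesics form the unit tangent bundle of $D$. Average (\ref{cross}) over its compact quotient by $\Gamma$, and unfold the sum over $j$. By Crofton's formula, the invariant measure of the marked geodesics with $y(0)>0>y(z_k)$ and $0\leq x(0)\leq R$ is a constant times $R\,d(0,z_k)$. The averaged left side is therefore a positive constant times $R\Lc$. Dividing by $R$ and letting $R\to\infty$ completes the proof of (\ref{quant}).

\section{Averaging over impurities}
\subsection{One impurity}
Fix $\eta>0$, a configuration $w$ and a site $l$. Replace $w_l$ by a real number $\omega$, and mark the new quantities by primes. We first show that
\begin{equation}\label{change}
q'-q=-\frac1{2\pi}\sum_{j\neq k}(c_{jk}'-c_{jk})\,\alpha_{jk},\qquad \alpha_{jk}=\Im(U_j\bar U_k).
\end{equation}
Consider any unitary $S'=SV$ with $V-1$ in the HS class. Then $W'=V^*W\,UVU^*$. If $V-1$ has finite rank, $\det(W^{-1}W')=1$, and hence $\dett W'=\dett W\,e^{-\Tr(W'-W)}$. Computing the trace cell by cell, we find
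\begin{equation}\label{detchange}
\dett W'=\dett W\,\exp\Bigl\{-\sum_{j\neq k}(c'_{jk}-c_{jk})(U_j\bar U_k-1)\Bigr\}.
\end{equation}
The sum converges absolutely and is continuous in $V$ in the HS norm, by the Cauchy-Schwarz inequality and (\ref{energy}). Truncating the spectral expansion of $V$ therefore extends (\ref{detchange}) to all $V$. As the coupling moves along the segment from $w_l$ to $\omega$, the difference $S'-S$ is HS and varies continuously, because $1_lG$ and $G1_l$ do. Taking continuous arguments gives (\ref{change}).

Now let $\omega$ have the Cauchy law $P_{w_l}$ with centre $\operatorname{Re}w_l$ and width $\Im w_l$, and denote the average by $\langle\cdot\rangle$. For real $w_l$ this law is a point mass. The resolvent is bounded and holomorphic in $w_l$ in the upper half-plane, and continuous up to the real axis. Poisson's formula gives $\langle G'\rangle=G$, so
\begin{equation}\label{lloyd}
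\langle S'_{jk}\rangle=S_{jk}\qquad\text{for }j,k\neq l .
\end{equation}
For distinct $j,k,l$ we thus have
\[
\langle c'_{jk}\rangle-c_{jk}=\bigl\langle\|S'_{jk}-S_{jk}\|_2^2\bigr\rangle=:\kappa^l_{jk}\geq0 .
\]
Unitarity of $S$ and $S'$ and (\ref{lloyd}) imply, for $k\neq l$,
\[
\sum_{j\neq l}\bigl\langle(S'_{jk}-S_{jk})^*(S'_{jk}-S_{jk})\bigr\rangle+\bigl\langle S_{lk}'^{\,*}S_{lk}'\bigr\rangle=S_{lk}^*S_{lk}.
\]
Taking the trace, and arguing in the same way for the rows, we obtain
\begin{equation}\label{marg}
\sum\nolimits_j\kappa^l_{jk}+\langle c'_{lk}\rangle\leq c_{lk},\qquad
\sum\nolimits_k\kappa^l_{jk}+\langle c'_{jl}\rangle\leq c_{jl}.
\end{equation}
In particular $\sum_{j\neq k}\langle\|S_{jk}'-S_{jk}\|_2^2\rangle$ is finite, and (\ref{change}) may be averaged term by term.

The array $\langle c'_{jk}\rangle-c_{jk}$ is absolutely summable by (\ref{marg}) and conserved by (\ref{cons}). Since $\alpha$ is antisymmetric, we may replace $\alpha_{jk}$ in the averaged sum by
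\[
\Delta(j,k,l)=\alpha_{jk}+\alpha_{kl}+\alpha_{lj}.
\]
This vanishes if $j$ or $k$ equals $l$. We conclude that
\begin{equation}\label{one}
|\langle q'\rangle-q|\leq I_l(w):=\sum_{j,k}\kappa_{jk}^l\,|\Delta(j,k,l)| .
\end{equation}
Up to a sign, $\Delta$ is twice the Euclidean area of a triangle inscribed in the unit circle:
\begin{equation}\label{triangle}
|\Delta(j,k,l)|=\tfrac12\,|U_j-U_k|\,|U_k-U_l|\,|U_l-U_j| .
\end{equation}
Hence (\ref{marg}) gives
\begin{equation}\label{Ibound}
I_l\leq\sum_{j\neq l}(c_{jl}+c_{lj})|U_j-U_l|^2,\qquad I:=\sum_lI_l\leq C\Ec .
\end{equation}
The essential property of $\Delta$, which follows from (\ref{triangle}) and (\ref{B2}), is
\begin{equation}\label{area}
\sum_{g\in\Gamma}|\Delta(gj,gk,gl)|\leq C\qquad\text{for all }j,k,l .
\end{equation}
On the Euclidean plane the corresponding sum grows with the area of the triangle, as in Connes' area formula \cite{ass}.

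\subsection{Summation}
For $0\leq r<1$ consider independent couplings
\[
w_j=i\gamma\,\frac{1+re^{i\theta_j}}{1-re^{i\theta_j}},\qquad\theta_j\text{ uniform on }[0,2\pi).
\]
Let $\sigma_r(\zeta)$ be the mean of $q$ for these couplings. By (Q2), $\sigma_r$ is continuous up to $\eta=0$. We now compare it with $\sigma$.

Given the $w_j$, draw $\omega_j$ independently from $P_{w_j}$. By the mean value property, $\omega_j$ has the Cauchy law of Section~2. Take also independent times $\tau_j$, uniform on $(0,1)$. Let $w^p_j=\omega_j$ if $\tau_j<p$, and $w^p_j=w_j$ otherwise. The function $F(p)=\Eb\,q(w^p)$ is continuous by (Q1), with $F(0)=\sigma_r(\zeta)$ and $F(1)=\sigma(\zeta)$.

Make the replacements first in a finite set $\Lambda$ only. This gives a configuration $w^{p,\Lambda}$ and a polynomial $F_\Lambda(p)$. Its derivative is the sum over $l\in\Lambda$ of the mean effects of the replacement at $l$. Since $I_l=0$ once $w_l$ has been replaced, (\ref{one}) yields
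\begin{equation}\label{russo}
|F_\Lambda'(p)|\leq(1-p)^{-1}\,\Eb\,I(w^{p,\Lambda}).
\end{equation}
As $\Lambda\uparrow\Gamma$, the configurations $w^{p,\Lambda}$ converge locally to $w^p$, and $F_\Lambda\to F$.

We claim that also $I(w^{p,\Lambda})\to I(w^p)$. Each $\kappa^l_{jk}$ converges, by Lemma~\ref{lem1}(i) and bounded convergence. For fixed $l$, the tails of the sum over $j,k$ are uniformly small, by (\ref{marg}) and the HS convergence of $[S,1_l]$. The tails of the sum over $l$ are uniformly small, by (\ref{Ibound}) and the HS convergence of $[S,U]$. This proves the claim. Moreover $I$ is bounded at fixed $\eta$ and $r$. We may therefore integrate (\ref{russo}) over $[0,p_0]$, let $\Lambda\uparrow\Gamma$, and then let $p_0\to1$:
\[
|\sigma(\zeta)-\sigma_r(\zeta)|\leq\int_0^1\frac{\Eb\,I(w^p)}{1-p}\,dp .
\]
The configuration $w^p$ is stationary. By (\ref{area}) and (\ref{marg}),
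\[
\Eb\,I(w^p)=\sum_{j,k}\Eb\,\kappa^o_{jk}\sum_{l\in\Gamma}|\Delta(lj,lk,l)|\leq C\,\Eb\bigl[c_o\,1_{\{\tau_o\geq p\}}\bigr].
\]
Writing $\Eb_p$ for the expectation over $w^p$, $\nu$, $v$ conditioned on $\tau_o\geq p$, we arrive at
\begin{equation}\label{main}
|\sigma(\zeta)-\sigma_r(\zeta)|\leq C\sup_{p<1}\Eb_p\,c_o .
\end{equation}
The constant does not depend on $\eta$, $r$ or $\gamma$.

Under $\Eb_p$ the couplings are independent, and averaging a bounded holomorphic function over any one of them gives its value at $i\gamma$. By local convergence, the average of $G$ over all couplings is the resolvent $G_\gamma$ with $w_j\equiv i\gamma$. Let $B$ be a sufficiently large fixed ball centred at $0$, and put $X=1+\Tr(1_B\Im G\,1_B)$. By (\ref{ward}) and Lemma~\ref{lem2},
\begin{equation}\label{wegner}
\Eb_pX\leq C',
\end{equation}
with $C'$ depending on $\gamma$, but not on $\eta,p,r$. The same bound holds for $\Eb X$ when all $w_j=\omega_j$.

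There are two estimates of $c_o$. From (\ref{ward}),
\begin{equation}\label{co}
c_o\leq\|1_o(S-1)\|_2^2\leq C(\eta+\Im w_o)\Tr(1_o\Im G\,1_o).
\end{equation}
From (\ref{cut}) with $f=1_o$, we get $c_o\leq CX^{3/4}$. Use the first estimate when $\Im w_o\leq\varepsilon$ and the second one otherwise. H\"older's inequality gives
\[
|\sigma(\zeta)-\sigma_r(\zeta)|\leq C'\Bigl(\eta+\varepsilon+\Pb(\Im w_o>\varepsilon)^{1/4}\Bigr).
\]
For each $\varepsilon>0$ the probability tends to zero as $r\to1$. Since every $\sigma_r$ is continuous up to the real axis, the limit
\begin{equation}\label{limit}
\sigma(E)=\lim_{\eta\downarrow0}\sigma(E+i\eta)
\end{equation}
exists uniformly on bounded intervals, and is continuous. Taking instead $r=0$ in (\ref{main}) and (\ref{co}), we obtain
\begin{equation}\label{meanfield}
|\sigma(E)-\sigma_0(E)|\leq C\gamma\;\Eb\Tr\bigl(1_o\Im G_\gamma(E)\,1_o\bigr).
\end{equation}

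\section{Spectrum and transport}
\begin{theorem}\label{thm1}
Let $b\geq0$ and $\gamma>0$, and let the laws of $\nu_j$ and $v_j$ be arbitrary as in Section~2. The Hall conductance {\rm(\ref{limit})} is continuous on the real line. The non-random open set $\Mc=\{E:\sigma(E)\notin\Zb\}$ has the following properties.

{\rm(a)} Almost surely, the essential support of the a.c. spectrum of $H$ contains almost every point of $\Mc$. In particular, $\Mc\subset\spec_{ac}H$.

{\rm(b)} For every $E\in\Mc$,
\begin{equation}\label{ballistic}
\liminf_{\eta\downarrow0}\;\eta^2\sum_{j\in\Gamma}d(0,z_j)\,\Eb\,\bigl\|1_j(H-E-i\eta)^{-1}1_o\bigr\|_2^2>0 .
\end{equation}
\end{theorem}

The inequality (\ref{ballistic}) is the resolvent form of ballistic transport. With one factor of $\eta$ removed, the expression is the energy-resolved mean distance travelled in a time of order $1/\eta$.

\begin{proof}
Continuity has just been proved. Part (b) follows from the first inequality in (\ref{quant}) and stationarity.

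For (a), let $\Pi$ be the spectral resolution of $H$, and let $\rho_j(E)$ be the density of the a.c. part of the measure $\Tr(1_{O_j}\Pi(dE)1_{O_j})$. By Fatou's theorem on Poisson integrals and Fubini's theorem, for almost every $E$ we have, almost surely,
\[
Y_o\leq\Tr\bigl(1_{O}\Im G(E+i\eta)1_{O}\bigr)\longrightarrow\pi\rho_o(E).
\]
These traces have bounded means by (\ref{wegner}), so their powers with exponent $3/4$ are uniformly integrable. Now (\ref{quant}) gives
\begin{equation}\label{acbound}
\dist\bigl(\sigma(E),\Zb\bigr)\leq C\,\Eb\,\rho_o(E)^{3/4}\qquad\text{for almost every }E.
\end{equation}
For almost every $E\in\Mc$, the shift-invariant event that $\rho_j(E)>0$ for some $j$ thus has positive probability. By ergodicity it has probability one. A second application of Fubini's theorem proves (a).
\end{proof}

It remains to show that $\Mc$ meets every Landau band.

\begin{theorem}\label{thm2}
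Let $b>\frac12$. Let $E_-<E_+$ lie outside $\spec H_b$ and enclose at least one Landau level {\rm(\ref{landau})}. Fix the law of $v_j$, with $M<\dist(E_\pm,\spec H_b)$. There is $\gamma_0>0$ with the following property. For each $\gamma\in(0,\gamma_0)$ there is $\varepsilon>0$ such that, whenever $\Pb(\nu_j\neq0)<\varepsilon$, the set $\Mc\cap(E_-,E_+)$ contains a non-empty open interval. This interval almost surely belongs to the a.c. spectrum of $H$, and {\rm(\ref{ballistic})} holds at each of its points.
\end{theorem}

\begin{proof}
Let $E$ be one of $E_\pm$, and let $N(E)$ be the number of Landau levels below $E$. Assume first that there are no vortices, and set $w_j=0$. The point $E$ lies in a gap of $H_b+v$. Let $P$ be the spectral projection below $E$. We will show that
\begin{equation}\label{index}
\lim_{\eta\downarrow0}q=\operatorname{ind}(PUP)=N(E).
\end{equation}

In this case
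\[
S=\exp\bigl(2\pi i\,\Phi_\eta(H_b+v)\bigr),\qquad\Phi_\eta(\lambda)=\pi^{-1}\arg(\lambda-E+i\eta)\in(0,1).
\]
As a function of $(\lambda+M+1)^{-1}$, $\Phi_\eta$ extends holomorphically to a neighbourhood of $[0,1]$. By Lemma~\ref{lem1} and the Cauchy integral formula, $\exp(2\pi is\,\Phi_\eta(H_b+v))$, $0\leq s\leq1$, is a path in $\mathfrak B$. With a barrier added, this path depends continuously on $t$, and its commutator with $U$ tends to zero uniformly in $s$ as $t\to\infty$. Hence the branch (\ref{q}) is the one obtained by continuation along the path from $s=0$.

As $\eta\to0$, the Cauchy formula gives $\Phi_\eta(H_b+v)\to P$ in $\mathfrak B$. So the limit of $2\pi q$ is the increment of $\arg\dett W_s$ along
\[
W_s=e^{-2\pi isP}e^{2\pi isUPU^*},\qquad0\leq s\leq1 .
\]
With $Z=UPU^*-P$, the formula (\ref{dlog}) becomes
\[
\partial_s\log\dett W_s=2\pi i\Bigl[(1-e^{2\pi is})\Tr Z^2(1-P)-(1-e^{-2\pi is})\Tr Z^2P\Bigr].
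\]
Integrating over $s$, we find that $q$ tends to
\[
\Tr Z^2(1-P)-\Tr Z^2P=\|(1-P)UP\|_2^2-\|PU(1-P)\|_2^2 .
\]
This is the Fredholm index of $PUP$ on the range of $P$.

The index does not change when $v$ is scaled to zero, since the gap stays open. Nor does it change when $U$ is replaced by $z/|z|$, since $(U-z/|z|)P$ is compact. For $v=0$, let $n_m$ be the rank of $P$ at angular momentum $m$. By Section~2.1, $n_m=N(E)$ for $m\leq0$, and $n_m=0$ for large $m$. Multiplication by $z/|z|$ raises $m$ by one, so the index is $\sum_m(n_m-n_{m+1})=N(E)$. This proves (\ref{index}).

Still without vortices, the gap keeps $G_\gamma(E+i\eta)$ bounded for all small $\gamma\geq0$ and all $\eta\in[0,1]$, uniformly in $v$. As in (Q2), the corresponding $q$ is uniformly continuous in $(\gamma,\eta)$. By (\ref{index}), $\sigma_0(E)\to N(E)$ as $\gamma\to0$. The norms $\|1_oG_\gamma\|_2$ also remain bounded, by (\ref{factor}) below, so the right side of (\ref{meanfield}) tends to zero. Choose $\gamma_0$ so that, for $\gamma<\gamma_0$ and $E=E_\pm$, the sum of this right side and $|\sigma_0(E)-N(E)|$ is less than $\frac14$.

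Fix such a $\gamma$ and allow vortices. Along any sequence of laws for which the probabilities $\Pb(\nu_j\neq0)$ are summable, the fluxes converge locally to zero almost surely. For $w_j\equiv i\gamma$, both $q$ and $\Tr(1_o\Im G_\gamma1_o)=\|1_oG_\gamma a^{1/2}\|_2^2$ are bounded, and they are continuous under local convergence when $\eta>0$. This remains true at $\eta=0$, because by Lemma~\ref{lem2} their continuity in $\eta$ is uniform in the fluxes. Their means therefore tend to the values without vortices as $\Pb(\nu_j\neq0)\to0$.

For small $\varepsilon$, (\ref{meanfield}) now gives $|\sigma(E_\pm)-N(E_\pm)|<\frac12$. Since $N(E_+)>N(E_-)$, the continuous function $\sigma$ takes a half-integer value at some point of $(E_-,E_+)$. A neighbourhood of this point lies in $\Mc$, and Theorem~\ref{thm1} applies.
\end{proof}

\noindent\textbf{Remark}. For $v=0$ and $\nu=0$, the energies $E_\pm$ may be taken arbitrarily close to $E_n$. The clean Hamiltonian then has no continuous spectrum between them, and the extended states are created by the disorder.

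\section{Discussion}
We have shown that, in the model (\ref{ham}), the Hall conductance can change only inside the a.c. spectrum. Negative curvature enters in three places. It makes the commutator with a flux quantum HS, it provides the spectral gap that controls the fluctuations of $q$, and it bounds the areas of triangles in (\ref{area}). All three properties fail on the Euclidean plane.

Several questions remain open. The Cauchy component may be arbitrarily narrow, but it is needed for (\ref{lloyd}), and purely bounded disorder is not covered. We have not excluded singular spectrum inside $\Mc$ or estimated the length of the metallic interval. Nor have we proved localization between the Landau levels, which would give exact plateaus. Finally, the self-adjoint extensions of \cite{lisovyy} are labeled by unitary matrices, and averaging over their phases also has a mean value property. It would be natural to try the present method on vortices with random boundary conditions and no electric impurities.

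\appendix
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
\section*{Appendix A}
Here we prove the two lemmas of Section~2.

\medskip\noindent\textit{Proof of Lemma~\ref{lem1}(i).} In the presence of the barrier,
\begin{equation}\label{factor}
\vartheta_kG=(H^{(\nu)}+1+t)^{-1}B_k,\qquad
B_k=\vartheta_k+\vartheta_k(1+\zeta-v)G+[H^{(\nu)},\vartheta_k]G .
\end{equation}
The first bound in (\ref{ell}) gives $\|B_k\|\leq C(1+\|G\|)$, uniformly in $t$ and $w$. By the diamagnetic inequality,
\[
\|1_k(H^{(\nu)}+1+t)^{-1}\|_2\leq\|1_o(H_{b=0}+1+t)^{-1}\|_2 .
\]
The right side is finite and tends to zero as $t\to\infty$. Hence
\begin{equation}\label{locHS}
\|1_{Q_k\cap O_k'}\,G\|_2\leq C(t)(1+\|G\|),
\end{equation}
and likewise for $G^*$. Changing $\vartheta_k$ to $1$ on $Q_k$ in (\ref{factor}) shows that $1_kG$ and $1_kG^*$ are HS. In that case $B_k$ has an additional potential term, bounded in terms of $|w_k|$, $t$ and $\|G\|$.

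Put $\tilde f=\sum_jf_j\chi_j$ and $J=[H^{(\nu)},\tilde f]$. Then
\begin{equation}\label{comm}
[G,f]=-GJG+G(f-\tilde f)-(f-\tilde f)G .
\end{equation}
The function $f-\tilde f$ and the coefficients of $J$, as a first order operator in $\nabla_{\!\Ac}$, are bounded by $Ch$, where $h=\sum_k|\nabla f|_k1_{Q_k\cap O'_k}$. By (\ref{ell}), $JG=hB$ with $\|B\|\leq C(1+\|G\|)$. By (\ref{locHS}), the HS norms of $Gh$ and $hG$ are at most $C(t)(1+\|G\|)\|\nabla f\|$. This proves the estimate.

Under local convergence the magnetic operators eventually agree near each $Q_k$, so the limiting $H^{(\nu)}$ can be used in (\ref{factor}). The adjoints of $B_k$ and $B$ are uniformly bounded and converge on a dense set, hence strongly. A fixed HS operator multiplied on the right by such a sequence converges in the HS norm. Thus $1_kG$ and $1_kG^*$ converge in this norm. So do $hG$ and $Gh$, whose tails in $k$ are uniformly small by (\ref{locHS}). The convergence of $[G,f]$ now follows from (\ref{comm}).\qed

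\medskip\noindent\textit{Proof of Lemma~\ref{lem1}(ii).} Let $T$ be $Ga^{1/2}$ or $G^*a^{1/2}$. By (\ref{ward}), $\|1_{O_k}T\|^2=Y_k$. Since $a=\eta$ on $O_k$, (\ref{ell}) shows that $\vartheta_kT$ maps $L^2(D)$ into $H^2_0(O_k)$ with norm at most $C(\eta+Y_k)^{1/2}$. In two dimensions, the embeddings of $H_0^2(O_k)$ into $L^2$ and into $H^1$ have singular values $s_n=O(n^{-1})$ and $s_n=O(n^{-1/2})$, respectively. Consequently,
\begin{equation}\label{sv}
\begin{gathered}
s_n\bigl(a^{1/2}G\,1_kJ\,Ga^{1/2}\bigr)\leq C(\eta+Y_k)\,n^{-3/2},\\
\|1_{O_k'}T\|_2^2\leq C(\eta+Y_k).
\end{gathered}
\end{equation}
Using (\ref{comm}), write $[S,f]=X_1+X_2$ with
\[
X_1=-2i\sum_{k\in\Lambda}a^{1/2}G\,1_kJ\,Ga^{1/2}.
\]
The functional $\sum_ns_n(\cdot)^{3/4}$ is subadditive \cite{mccarthy}, and $\sum_nn^{-9/8}<\infty$. Therefore
\[
\sum\nolimits_ns_n(X_1)^{3/4}\leq C\sum_{k\in\Lambda}(\eta+Y_k)^{3/4}.
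\]
In $X_2$, estimate the terms with $(f-\tilde f)1_k$, $k\in\Lambda$, by (\ref{sv}), and all terms with $k\notin\Lambda$ as in part (i). This gives
\[
\|X_2\|_2^2\leq C\sum_{k\in\Lambda}\eta(\eta+Y_k)+C'\sum_{k\notin\Lambda}|\nabla f|_k^2 .
\]
Here $\eta(\eta+Y_k)\leq C(\eta+Y_k)^{3/4}$, because $Y_k\leq1/\eta$. Finally, $S$ is unitary, so
\[
s_{2n-1}([S,f])\leq\min\{2,\;s_n(X_1)+s_n(X_2)\}.
\]
Hence $\|[S,f]\|_2^2\leq C\sum_ns_n(X_1)^{3/4}+C\|X_2\|_2^2$, which proves (\ref{cut}).\qed

\medskip\noindent\textit{Proof of Lemma~\ref{lem2}.} Put $Q^+=Q\cup O$. Given $M',\varepsilon>0$, there is $C'$ such that
\begin{equation}\label{ucp}
\|\psi\|_{L^2(Q)}\leq\varepsilon\|\psi\|_{L^2(Q^+)}+C'\bigl(\|u^{1/2}\psi\|+\|(H^{(\nu)}+V)\psi\|_{L^2(Q^+)}\bigr)
\end{equation}
for all fluxes, all complex $V$ with $|V|\leq M'$, and all $\psi$ in the domain of $H^{(\nu)}$.

Suppose not. Then there are $\psi_n$ of norm $1$ on $Q^+$ and of norm at least $\varepsilon$ on $Q$, for which the bracket tends to zero. Use the gauge $\Ac^{(b)}+\nu_o\,d\arg z$ on $Q^+$. Along a subsequence the fluxes $\nu_o$ converge, the potentials converge weak-$*$, and, by elliptic regularity, $\psi_n$ converges in $H^1_{loc}(Q^+\setminus\{0\})$. The limit solves a Schr\"odinger equation with a bounded potential and vanishes where $u>0$. It is zero by unique continuation \cite[Theorem 17.2.6]{hormander}. On the other hand, integration by parts and the diamagnetic inequality bound $|\psi_n|$ in $H^1$ near $Q$, hence in $L^4(Q)$. No mass can therefore concentrate at the vortex, and $\|\psi_n\|_{L^2(Q)}\to0$. This contradiction proves (\ref{ucp}).

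Let $\phi=(H^{(\nu)}+v-\sum_jw_ju_j-\zeta)\psi$. Sum the squares of (\ref{ucp}) over all cells, with $\varepsilon$ small, to get
\[
\|\psi\|^2\leq C'\Bigl(\sum\nolimits_j\|u_j^{1/2}\psi\|^2+\|\phi\|^2\Bigr).
\]
The imaginary part of $(\psi,\phi)$ bounds the sum by $C'\|\psi\|\|\phi\|$. Thus $\|\psi\|\leq C'\|\phi\|$. The same holds for the adjoint, so $G$ exists and $\|G\|\leq C'$. The bound on $\|1_kG\|_2$ follows as in the proof of Lemma~\ref{lem1}(i).\qed

\renewcommand{\theequation}{B.\arabic{equation}}
\setcounter{equation}{0}
\section*{Appendix B}
We prove that, for all $x,y,z\in D$,
\begin{gather}
\sum_{g\in\Gamma}|gx-gy|^2\leq C\,d(x,y),\label{B1}\\
\sum_{g\in\Gamma}|gx-gy|\,|gy-gz|\,|gz-gx|\leq C .\label{B2}
\end{gather}
Isometries near the identity are uniformly bi-Lipschitz for the Euclidean distance. Since $\Gamma$ is discrete, each sum is bounded by a constant times the corresponding Haar integral over $PSU(1,1)$. These integrals are invariant under moving all the points by one isometry. With $\xi=g^{-1}(0)$,
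\[
|gx-gy|=\frac{|x-y|\,(1-|\xi|^2)}{|1-\bar\xi x|\,|1-\bar\xi y|}\,,
\]
and the Haar integral becomes an integral over $d\mu(\xi)$.

For (\ref{B1}) we may take $x=0$. The integral is then
\[
4|y|^2\int_D\frac{d^2\xi}{|1-\bar\xi y|^2}=4\pi\ln\frac1{1-|y|^2}\leq4\pi\,d(0,y).
\]

For (\ref{B2}), the integrand at fixed $g$ is the modulus of a function holomorphic in each of $x,y,z$ on the closed disk. It is bounded by its Poisson integral in the three variables. It therefore suffices to bound the Haar integral for three distinct points of the unit circle. All such triples are equivalent under isometries and permutations, so the integral has one and the same value,
\[
4\,|x-y|\,|y-z|\,|z-x|\int_D\frac{(1-|\xi|^2)\,d^2\xi}{|1-\bar\xi x|^2\,|1-\bar\xi y|^2\,|1-\bar\xi z|^2}\,.
\]
Near each of the three points the integrand is bounded by a multiple of the Poisson kernel, which is integrable over the disk. This value is thus finite, and (\ref{B2}) follows.

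\begin{thebibliography}{99}
\bibitem{aw} M. Aizenman, S. Warzel, \textit{Resonant delocalization for random Schr\"odinger operators on tree graphs}, J. Eur. Math. Soc. \textbf{15}, (2013), 1167--1222.
\bibitem{altland} A. Altland, T. Micklitz, D. Sharma, M. Usoltcev, C. Wille, \textit{Theory of Anderson localization on the hyperbolic plane}, preprint \texttt{arXiv:2604.24917}.
\bibitem{ass} J. E. Avron, R. Seiler, B. Simon, \textit{Charge deficiency, charge transport and comparison of dimensions}, Comm. Math. Phys. \textbf{159}, (1994), 399--422.
\bibitem{becker} S. Becker, I. Oltman, \textit{Disorder on the hyperbolic square lattice I: Anderson delocalization and absolutely continuous spectrum}, preprint \texttt{arXiv:2609.20798}.
\bibitem{bs} I. Benjamini, O. Schramm, \textit{Percolation in the hyperbolic plane}, J. Amer. Math. Soc. \textbf{14}, (2001), 487--507.
\bibitem{bjlp} L. Bruneau, V. Jak\v{s}i\'c, Y. Last, C.-A. Pillet, \textit{Conductance and absolutely continuous spectrum of 1D samples}, Comm. Math. Phys. \textbf{344}, (2016), 959--981.
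\bibitem{bgm} D. V. Bulaev, V. A. Geyler, V. A. Margulis, \textit{Quantum Hall effect on the Lobachevsky plane}, Physica \textbf{B337}, (2003), 180--185.
\bibitem{buttiker} M. B\"uttiker, \textit{Role of quantum coherence in series resistors}, Phys. Rev. \textbf{B33}, (1986), 3020--3026.
\bibitem{chm} A. L. Carey, K. C. Hannabuss, V. Mathai, \textit{Quantum Hall effect on the hyperbolic plane in the presence of disorder}, Lett. Math. Phys. \textbf{47}, (1999), 215--236.
\bibitem{chmm} A. L. Carey, K. C. Hannabuss, V. Mathai, P. McCann, \textit{Quantum Hall effect on the hyperbolic plane}, Comm. Math. Phys. \textbf{190}, (1998), 629--673.
\bibitem{chen} A. Chen, J. Maciejko, I. Boettcher, \textit{Anderson localization transition in disordered hyperbolic lattices}, preprint \texttt{arXiv:2310.07978}.
\bibitem{comtet} A. Comtet, \textit{On the Landau levels on the hyperbolic plane}, Ann. Phys. \textbf{173}, (1987), 185--209.
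\bibitem{desbois} J. Desbois, C. Furtlehner, S. Ouvry, \textit{Random magnetic impurities and the Landau problem}, Nucl. Phys. \textbf{B453}, (1995), 759--776.
\bibitem{exel} R. Exel, T. Loring, \textit{Almost commuting unitary matrices}, Proc. Amer. Math. Soc. \textbf{106}, (1989), 913--915.
\bibitem{fgw} J. Fr\"ohlich, G. M. Graf, J. Walcher, \textit{On the extended nature of edge states of quantum Hall Hamiltonians}, Ann. Henri Poincar\'e \textbf{1}, (2000), 405--442.
\bibitem{gks} F. Germinet, A. Klein, J. H. Schenker, \textit{Dynamical delocalization in random Landau Hamiltonians}, Ann. of Math. \textbf{166}, (2007), 215--244.
\bibitem{hormander} L. H\"ormander, \textit{The analysis of linear partial differential operators III}, Springer, (1985).
\bibitem{kt} A. S. Kechris, T. Tsankov, \textit{Amenable actions and almost invariant sets}, Proc. Amer. Math. Soc. \textbf{136}, (2008), 687--697.
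\bibitem{kitaev} A. Kitaev, \textit{Anyons in an exactly solved model and beyond}, Ann. Phys. \textbf{321}, (2006), 2--111, Appendix C.
\bibitem{klein} A. Klein, \textit{Extended states in the Anderson model on the Bethe lattice}, Adv. Math. \textbf{133}, (1998), 163--184.
\bibitem{laughlin} R. B. Laughlin, \textit{Quantized Hall conductivity in two dimensions}, Phys. Rev. \textbf{B23}, (1981), 5632--5633.
\bibitem{lisovyy} O. Lisovyy, \textit{Aharonov-Bohm effect on the Poincar\'e disk}, J. Math. Phys. \textbf{48}, (2007), 052112; preprint \texttt{math-ph/0702066}.
\bibitem{lloyd} P. Lloyd, \textit{Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states}, J. Phys. \textbf{C2}, (1969), 1717--1725.
\bibitem{mccarthy} C. A. McCarthy, \textit{$c_p$}, Israel J. Math. \textbf{5}, (1967), 249--271.
\bibitem{openai} OpenAI, \textit{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint, (2026), \texttt{github.com/openai/math}.
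\bibitem{simon} B. Simon, \textit{Trace ideals and their applications}, 2nd edition, Amer. Math. Soc., (2005).
\end{thebibliography}
\end{document}
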